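# Zilber–Pink plus Bogomolov for 1-motives

Claude

*Autonomous unpublished manuscript*

Keywords: 1-motives; Poincaré biextension; unlikely intersections; heights. AMS classification: 11G50, 14G40, 14K15.

**Abstract:** *we prove a common strengthening of the Zilber–Pink and Bogomolov conjectures, in every dimension, for torus torsors over a fixed abelian variety. It applies to the Poincaré biextension, hence to the unipotent radicals attached to families of 1-motives, and to all semi-abelian varieties.*

The 1-motives with a given abelian part are blended extensions, classified by a torus torsor over an abelian variety. Bertrand [B] showed how self-duality lowers the unipotent radical of their monodromy groups. The loci where this radical drops are the special subvarieties of the torsor, Ribet sections included [BE]. We recall their description in §1.

One then wants to know how often the radical drops in a given family. The Zilber–Pink conjecture says that a drop larger than the dimension of the family is confined to a proper closed subset. It was proved for abelian varieties in [O1], and a proof for all mixed Shimura varieties has just appeared ([O2], which we know through [DO]). That statement concerns exact relations. We show that *approximate* relations, even with real coefficients, are just as rare: outside a proper closed subset, their height is bounded away from zero. See Theorem 1 of §2, whose proof does not use [O2]. For semi-abelian varieties, the Bogomolov theorem [U], [Z], [DP] and its combination with Mordell–Lang [P], [R] were known. Varying subgroups were treated for curves or under non-degeneracy hypotheses, for instance in [H1], [M], [Vi]. The case of abelian varieties is implicit in the sequence theorem of [O1].

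The proof occupies §3 and the appendix. Its general plan is that of [O1]: one separates the scales of height, applies the method of Vojta and Faltings [Vo], [F], and compares two measures on the bounded scale. The new difficulties are that toric heights are not semipositive on a biextension, and that their measures are singular. For the first, we adapt a device of Kühne [K]. The second is handled by the monodromy of the family in the step $W_{-2}$ studied in [B] (Lemma 8). In §4 we deduce a uniform version and the semi-abelian case. Our constants are not effective, and the abelian part stays fixed throughout.

## §1. Reminders on torus torsors

We fix an embedding $\overline{\mathbf Q}\subset\mathbf C$. Subvarieties are closed and irreducible.

A *torsor* $\varpi:P\to A$ is given by an abelian variety $A/\overline{\mathbf Q}$, a lattice $\Gamma$, and a homomorphism $\chi\mapsto\mathcal L_\chi$ from $\Gamma$ to the symmetric rigidified line bundles on $A$. A point of $P$ above $a$ is a multiplicative family of non-zero vectors $u_\chi\in\mathcal L_\chi(a)$. A morphism of torsors is a homomorphism of abelian varieties with a compatible map of lattices in the opposite direction. An example is $[m]:(a,u)\mapsto(ma,u^{m^2})$.

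Put $V=\operatorname{Lie}A(\mathbf C)$, $U=\operatorname{Hom}(\Gamma,\mathbf C)$ and $\mathfrak p=V\oplus U$. We view $NS(A)_{\mathbf R}$ as a space of Hermitian forms on $V$. The classes $H_\chi$ of the $\mathcal L_\chi$ define $H:V\times V\to U$. At each place $v$, the canonical metrics give a map
$$\ell_v:P(\mathbf C_v)\to U_{\mathbf R},\qquad \ell_v(x)(\chi)=\log\|u_\chi\|_v .$$
By Appell–Humbert, $P(\mathbf C)$ has universal cover $V\times U$, on which $\ell(z,w)=\operatorname{Re}w-\frac\pi2H(z,z)$. The forms
$$dz,\qquad \theta=2\partial\ell=dw-\pi H(dz,z)$$
descend to $P(\mathbf C)$ and identify each tangent space with $\mathfrak p$. Morphisms respect all these data.

A *subalgebra* of $\mathfrak p$ is a sum $\mathfrak s=V_{\mathfrak s}\oplus U_{\mathfrak s}$ of complex subspaces, with $U_{\mathfrak s}$ defined over $\mathbf R$ and $H(V_{\mathfrak s},V_{\mathfrak s})\subset U_{\mathfrak s}$. It defines a foliation of $P(\mathbf C)$, whose leaves lift to the affine subspaces
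$$z-z_0\in V_{\mathfrak s},\qquad w-w_0-\pi H(z-z_0,z_0)\in U_{\mathfrak s}.$$
We say that $\mathfrak s$ is

- an *ideal* if $H(V_{\mathfrak s},V)\subset U_{\mathfrak s}$;
- *real* if $V_{\mathfrak s}$ is the image of an element of $\operatorname{End}(A)\otimes\mathbf R$;
- *rational* if $V_{\mathfrak s}$ is tangent to an abelian subvariety and $U_{\mathfrak s}$ is defined over $\mathbf Q$.

A symmetric line bundle is determined by its class up to 2-torsion. Hence, up to isogeny, a rational ideal $\mathfrak n$ defines a quotient torsor $P/\mathfrak n$, and a rational subalgebra $\mathfrak s$ defines a torsor $P_{\mathfrak s}$ with a finite morphism to $P$. The *special subvarieties* with algebra $\mathfrak s$ are the components of the inverse images, under the $[m]$, of the image of $P_{\mathfrak s}$.

Let $X$ be a subvariety of $P_{\mathbf C}$, with smooth locus $X^{sm}$. We write $\mathfrak g(X)\subset\mathfrak p$ for the span of its tangent spaces at smooth points. We call $\gamma\in\operatorname{Hom}(\Gamma,\mathbf Z)$ a *central period* of $X$ if some loop in $X^{sm}$ acts by $(z,w)\mapsto(z,w+2\pi i\gamma)$. Let $U_X$ be the span of the central periods.

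**Lemma 1:** *let $B$ be the abelian subvariety generated by the differences of points of $\varpi(X)$, and let $A'$ be the direction of the smallest torsion coset containing $\varpi(X)$.*

*i) We have $\mathfrak g(X)=\operatorname{Lie}B\oplus U_X$ and $H(\operatorname{Lie}B,\operatorname{Lie}A')\subset U_X$. In particular, $\mathfrak g(X)$ is a rational ideal if $A'=A$.*

*ii) Let $\alpha_0$ and $\alpha(u)$ be exterior forms in $dz,\theta$ with constant coefficients, the latter linear in $u\in U$. If $\alpha_0+\alpha(\ell)$ vanishes on $X$, then so does $\alpha(\gamma)$ for every central period $\gamma$.*

*Proof:* for a morphism from $X^{sm}$ to a semi-abelian variety, the image of $H_1(X^{sm},\mathbf Q)$ is the $H_1$ of the subgroup generated by the differences. So the loops of $X^{sm}$ give a lattice in $\operatorname{Lie}B$, and their commutators show that $H(\operatorname{Lie}B,\operatorname{Lie}B)\subset U_X$.

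Let $\chi\in\Gamma$ kill $U_X$, and let $a+B$ be the coset containing $\varpi(X)$. Over this coset, the $\mathbf G_m$-torsor $\mathcal L_\chi^\times$ is a semi-abelian variety. The image of $\pi_1(X^{sm})$ meets $\pi_1(\mathbf G_m)$ trivially, so $X$ maps into a coset of an abelian subvariety. Therefore $\mathcal L_\chi|_{a+B}$ is torsion and $\chi(\ell)$ is constant on $X$. The second fact gives $\mathfrak g(X)\subset\operatorname{Lie}B\oplus U_X$. By the first, the homomorphism $A\to B^\vee$ attached to $\mathcal L_\chi$ sends $a+B$ to a torsion point, so it kills $A'$.

Now pass to the universal cover of $X^{sm}$. An identity involving $z,w,\bar z,\bar w$ persists when $\bar z,\bar w$ are evaluated at an independent point $y'$. Moving $y'$ along a loop with central period $\gamma$ fixes $dz,\theta$ and changes $\ell$ by $-\pi i\gamma$. This proves ii).

Finally, suppose that a linear form $\beta(dz)+\chi(\theta)$ vanishes on $X$. Fixing $y'$ and integrating along the same loops shows that $\chi$ kills $U_X$. Then $\chi(\theta)=0$ on $X$, so $\beta$ kills $\operatorname{Lie}B$. This completes i). ∎

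**Lemma 2** ([GK], Theorem 1.1; see also [C]): *let $\Lambda$ be a connected complex submanifold of an affine subspace $\mathcal E\subset V\times U$, and let $W$ be the Zariski closure of its image in $P$. Then*
$$\dim W+\dim\mathcal E-\dim\Lambda\ge\dim\mathfrak g(W).$$

This is the Ax–Schanuel theorem for the following variation of mixed Hodge structure. Each $\mathcal L_\chi^2$ is a pull-back of the Poincaré bundle, so $P$ carries a family of 1-motives, whose period map is an algebraic embedding of $V\times U$. The right side in [GK] is the dimension of an orbit of the monodromy group of $W$, which is at least $\dim\mathfrak g(W)$ by Lemma 1.

We need its consequence for products. For abelian varieties, compare the product tangent obstruction of [O1].

**Lemma 3:** *let $P=\prod P_i$ and $Z=\prod X_i\subset P_{\mathbf C}$, where no $\varpi(X_i)$ lies in a proper torsion coset. Let $\mathfrak s$ be a subalgebra, and let $\Omega\subset Z^{sm}$ be the dense open set where $\dim(T_xZ+\mathfrak s)$ is maximal. Then either $T_xZ\cap\mathfrak s=0$ on $\Omega$, or some $\mathfrak g(X_i)$ contains a non-zero rational ideal of $\mathfrak p_i$ which lies in $T_xZ+\mathfrak s$ for all $x\in\Omega$.*

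*Proof:* suppose that the involutive distribution $TZ\cap\mathfrak s$ on $\Omega$ is non-zero. Take a very general $x\in\Omega$, a small piece $\Lambda$ of its leaf, and the Zariski closure $W$ of $\Lambda$. Put $\mathfrak n=\mathfrak g(W)\ne0$.

A lift of $\Lambda$ lies in a leaf of $\mathfrak s\cap\mathfrak n$. At a point $x'\in\Lambda\cap W^{sm}$ we have $T_{x'}W\cap\mathfrak s=T_{x'}\Lambda$, so Lemma 2 gives $T_{x'}W+(\mathfrak s\cap\mathfrak n)=\mathfrak n$. Letting $x'$ tend to $x$, we obtain $\mathfrak n\subset T_xZ+\mathfrak s$.

As $x$ is very general, $W$ and $Z$ have the same $A'$ in Lemma 1. So $\mathfrak n$ is an ideal of $\operatorname{Lie}A'\oplus U$. This algebra surjects onto each $\mathfrak p_i$, hence $\operatorname{pr}_i\mathfrak n$ is an ideal of $\mathfrak p_i$. A suitable $[m]$, followed by the quotient by $\mathfrak n$, defines a morphism on $Z$ which contracts $W$. There are countably many such morphisms, so we may assume that this one is a submersion onto its image at $x$.

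It follows that $T_{x'}Z+\mathfrak n$ is constant for $x'\in W$ near $x$. Since $Z$ is a product, this space contains all the $\operatorname{pr}_iT_{x'}W$, and these span $\operatorname{pr}_i\mathfrak n$. Thus $\operatorname{pr}_i\mathfrak n\subset T_xZ+\mathfrak s$ for all $i$. By countability, one non-zero ideal works on a set of positive measure. By analyticity it works on all of $\Omega$. ∎

## §2. Heights modulo a subalgebra

Fix a polarization $H_0$ of $A$ and a Euclidean norm on $U_{\mathbf R}$, taking orthogonal sums on products. Let $\mathfrak s$ be a real subalgebra. The orthogonal projector onto $V_{\mathfrak s}$ lies in $\operatorname{End}(A)\otimes\mathbf R$, so the squared distance $M_{\mathfrak s}$ to $V_{\mathfrak s}$ lies in $NS(A)_{\mathbf R}$. Let $g_{\mathfrak s}$ be the distance to $U_{\mathfrak s}\cap U_{\mathbf R}$. With the usual local weights $n_v$, put
$$h_{\mathfrak s}(x)=\hat h_{M_{\mathfrak s}}(\varpi x)+\sum_v n_v\,g_{\mathfrak s}(\ell_v(x)),\qquad x\in P(\overline{\mathbf Q}).$$
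This function is non-negative, and vanishes on every special subvariety with algebra $\mathfrak s$. For a morphism $j$, we have $h_{j\mathfrak s}(jx)\le C\,h_{\mathfrak s}(x)$, with $C$ independent of $\mathfrak s$ and $x$.

**Theorem 1:** *let $X$ be a subvariety of $P$ over $\overline{\mathbf Q}$, contained in no proper special subvariety. There exist $\varepsilon>0$ and a dense Zariski open subset $X^\circ$ of $X$ such that*
$$h_{\mathfrak s}(x)\ge\varepsilon$$
*for every $x\in X^\circ(\overline{\mathbf Q})$ and every real subalgebra $\mathfrak s$ of codimension $>\dim X$.*

The bound on the codimension is sharp, already for curves in $\mathbf G_m^2$.

We deduce Theorem 1 from a statement on sequences. Fix a non-principal ultrafilter on a countable set of indices $n$. The expressions $\lim$, $O$, $o$ and "almost all $n$" refer to it. Let $\overline{\mathbf Q}{}^*$ be the corresponding ultrapower. A variety over this field is a sequence of varieties of bounded degree.

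A *chain* consists of torsors $P_1,\dots,P_r$, points $\xi_i\in P_i(\overline{\mathbf Q}{}^*)$, and sequences $N_i$ of perfect squares, such that
$$N_r=1,\qquad N_{i+1}=o(N_i),\qquad \xi_i\text{ has Weil height }O(N_i).$$
For a chain we write $P=\prod P_i$ and $\xi=(\xi_i)$. Let $\Delta$ multiply $V_i$ by $N_i^{-1/2}$ and $U_i$ by $N_i^{-1}$. It is compatible with $H$. A real subalgebra $\mathfrak s$ of $\mathfrak p$ is *null* if
$$\lim\Big(\hat h_{M_{\mathfrak s}\circ\Delta}(\varpi\xi)+\sum_v n_v\,g_{\mathfrak s}(\Delta\ell_v(\xi))\Big)=0 .$$

We use two kinds of algebraically closed subfields of $\overline{\mathbf Q}{}^*$. For $i<r$:

- $K_i$ consists of the elements of height $o(N_i)$;
- $K_i'$ consists of the elements of bounded degree and height $O(N_i)$.

Put $K_r=K_r'=\overline{\mathbf Q}$. For $K'_r$ this agrees with the rule above, by Northcott's theorem. Let $X_i$ and $X_i'$ be the loci of $\xi_i$ over $K_i$ and $K_i'$, and set
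$$Z=\prod X_i,\qquad Z'=\prod X_i',\qquad Y=X_r=X_r'.$$
A *complex model* of $Z$ is obtained by choosing, for each $i$ separately, a finitely generated field of definition of $X_i$ inside $K_i$ and a $\overline{\mathbf Q}$-embedding of it into $\mathbf C$. The same applies to $Z'$. A subalgebra $\mathfrak s$ is *transversal* to $Z$, or to $Z'$, if it meets trivially the tangent space at some smooth point of some complex model.

**Theorem 2:** *let $\mathfrak s$ be null for a chain, and let $Z_{\mathbf C}$ be a complex model of $Z$. Then $\mathfrak g(Z_{\mathbf C})\subset T_xZ_{\mathbf C}+\mathfrak s$ for general $x$.*

*Proof of Theorem 1, granting Theorem 2:* otherwise there are a generic sequence $(x_n)$ in $X$ and real subalgebras $\mathfrak s_n$ of codimension $>\dim X$ with $h_{\mathfrak s_n}(x_n)\to0$. In this proof, $P$ denotes the given torsor.

Start with $P_1=P$ and $\xi_1=(x_n)$. If $\xi_i$ has bounded height, stop and put $r=i$. Otherwise take $N_i$ comparable to this height, so that $\dim X_i>0$. Choose a complex model of $X_i$. By Lemma 1,

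$(\alpha)$ $\mathfrak g(X_i)$ *is a rational ideal of* $\mathfrak p_i$.

Let $\xi_{i+1}$ be the image of $\xi_i$ in $P_{i+1}=P_i/\mathfrak g(X_i)$. Since $X_i$ maps to a point, $\xi_{i+1}$ is defined over $K_i$. The process stops and gives a chain. As $\dim X_i$ is at most the transcendence degree of $\xi_i$ over $\xi_{i+1}$, we have
$$\dim Z\le\dim X,\qquad \dim\mathfrak g(Z)+\dim\mathfrak p_r/\mathfrak g(Y)=\dim P. \tag{1}$$

Let $j:P\to\prod P_i$ be the natural morphism. The real subalgebras form a compact set, so, as in [H2], we can put $\mathfrak s=\lim\Delta j(\mathfrak s_n)$. This subalgebra is null, because $\Delta$ decreases distances and the rescaled height of $\xi$ is bounded. Moreover,

$(\beta)$ $\mathfrak s$ *surjects onto* $\mathfrak p_r/\mathfrak g(Y)$.

Indeed, $Y$ maps to a point $y$ of $P_r/\mathfrak g(Y)$ which lies in no proper special subvariety, and the image $\mathfrak t$ of $\mathfrak s$ satisfies $h_{\mathfrak t}(y)=0$. The Néron–Tate height is positive definite over $\mathbf R$, so $M_{\mathfrak t}=0$. A real character $\chi$ killing $U_{\mathfrak t}$ therefore has $H_\chi=0$. It is then a real combination of integral characters with trivial line bundle, whose values at $y$ are multiplicatively independent numbers. Their logarithmic vectors are independent over $\mathbf R$, so $\chi=0$.

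Theorem 2, $(\beta)$ and (1) now give
$$\dim X+\dim\mathfrak s\ \ge\ \dim(\mathfrak g(Z)+\mathfrak s)\ \ge\ \dim P.$$
This contradicts the hypothesis on $\mathfrak s_n$. ∎

The proof of Theorem 2 uses four operations on chains.

*Quotients.* We may divide a $P_i$ by a rational ideal. The image of a null subalgebra is null, and so is its sum with that ideal.

*Restrictions.* Suppose that each $\xi_i$ lies in a fixed special subvariety with algebra $\mathfrak p_i'$. After applying one $[m]$ to all factors, we may replace $P_i$ by the torsor attached to $\mathfrak p'_i$. If $\mathfrak s$ is null, so is $\mathfrak s\cap\bigoplus\mathfrak p_i'$.

*Powers.* The $m$-th power is indexed by tuples $(n_1,\dots,n_m)$, with limit $\lim_{n_1}\cdots\lim_{n_m}$. Its last torsor is $P_r^m$, with the point $(\xi_{r,n_1},\dots,\xi_{r,n_m})$. The others are the $P_i$, $i<r$, each taken $m$ times, with points $\xi_{i,n_j}$ and scales $N_{i,n_j}$. The iterated limit separates these scales. If $\mathfrak s$ is null, so is $\mathfrak s^m$.

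*Adjoining parameters.* Fix a complex model $Z_{\mathbf C}$. For $i<r$, let $\omega_i\in\mathbf G_m^{m_i}(K_i)$ generate the chosen field of definition of $X_i$. Replace $P_i$ by $P_i\times\mathbf G_m^{m_i}$ and $\xi_i$ by $(\xi_i,\omega_i)$. A null subalgebra, extended by zero, stays null.

**Lemma 4:** *i) the varieties $Z$ and $Z'$ of the $m$-th power are products of $m$ copies of $Z$ and $Z'$.*

*ii) A subalgebra transversal to $Z_{\mathbf C}$ is transversal to $Z'$ after adjoining parameters.*

*Proof:* i) the iterated limit makes the last point generic in $Y^m$. For $i<r$, suppose that $\xi_{i,n_j}$ satisfies a new equation of bounded degree, with coefficients in the prescribed field. For each value of $n_j$, choose such an equation of almost minimal height, keeping the same bounds on degrees. This is a new equation for $\xi_i$ over $K_i$, or over $K'_i$, which is absurd.

ii) Choose a point $x$ of transversality such that each $x_i$ is generic over $\overline{\mathbf Q}(\omega_i)$. We can extend the embeddings so that $\xi_i\mapsto x_i$, and then extend them to a complex model of the new $Z'$. The new $X_i'$ lies in the locus of $(\xi_i,\omega_i)$ over $\overline{\mathbf Q}$, whose generic fibre over $\omega_i$ is $X_i$. So its tangent vectors at $(\xi_i,\omega_i)$ killed by $d\omega_i$ are tangent to $X_i$. ∎

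## §3. Null subalgebras and monodromy

We work with a product $\mathcal Z=\prod\mathcal Z_i$ in one of two cases:

- **(I)** $\mathcal Z=Z'$. Then $\mathcal Z_n$ is defined over a number field $F_n$ of bounded degree.
- **(II)** $P_r$ is a point and $\mathcal Z=Z$. Then $F_n$ is any number field of definition.

Put $d_i=\dim\mathcal Z_i$, $d=\sum d_i$ and $\nu=\prod N_i^{d_i}$. We take $F_n$ totally imaginary, and call $v_0$ its place given by $\overline{\mathbf Q}\subset\mathbf C$.

We use adelic line bundles on quasi-projective varieties ([YZ], §4.1, Theorem 5.2.2 and §5.4; [Gu]), through the following facts.

- A product of $d$ nef bundles with a nef or effective one is non-negative.
- If $L,L'$ are nef and $L^{d+1}>(d+1)L^dL'$, then $L-L'$ is big. In particular, a multiple of it has a non-zero section of norm at most 1 at all places.
- The product of $d$ curvature forms at $v_0$ has total mass the geometric degree, and it computes the effect of a change of metric at $v_0$.

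Let $M\in NS(A)_{\mathbf R}$, let $g$ be a difference of seminorms on $U_{\mathbf R}$, and let $\varphi$ be a bounded Lipschitz function on $U_{\mathbf R}\times A_r(\mathbf C)$. The triple $D=(M,g,\varphi)$ defines a bundle $D_n$ on $\mathcal Z_n$. It is the pull-back of $M\circ\Delta$, with its canonical metrics multiplied by $\exp(-g(\Delta\ell_v))$ at every place, and also by $\exp(-\varphi(\Delta\ell,\varpi_r))$ at $v_0$. Let $\mathbf 1$ be the constant bundle of height 1.

By a *nef class* we mean a non-negative combination of $\mathbf 1$ and of the following triples:

- $(M,g,f-g)$, where $g$ is a seminorm, $f$ is convex on $U_{\mathbf R}$, $f-g$ is non-negative and bounded, and $M\ge H_\chi$ for every linear form $\chi\le g$;
- $(M,0,\varphi)$, where $M\ge0$ and the smooth function $\varphi\ge0$ come from $A_r$, and the curvature is semipositive.

These do give nef bundles. For the first kind, $u_\chi$ identifies $(M,\chi,0)$ with $(M-H_\chi,0,0)$, a finite maximum of nef arithmetic divisors is nef, and one passes to the limit from rational data.

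A *class* is a difference of nef classes. This includes all the $(M,g,\varphi)$ with $\varphi$ smooth and compactly supported on $U_{\mathbf R}$ or on $A_r(\mathbf C)$. In case (II) we use only triples with $\varphi=0$, and we write multiples of $\mathbf 1$ separately.

Let $Q=\sum Q_i$, where $Q_i$ is formed from a large polarization of $A_i$ and the norm $\sum|\chi|$, summed over a basis of $\Gamma_i$. Each $Q_i$ is nef, and comes from an ample bundle on a compactification of $P_i$. For any class $D$ and large $C$, the class $C(Q+\mathbf 1)-D$ is nef plus effective. In case (II), $CQ-D$ already is. Also, $\nu Q_n^{d+1}$ is a combination, with bounded coefficients, of the heights of the $\mathcal Z_{i,n}$ divided by $N_i$. Hence the limits
$$\langle D_0\cdots D_d\rangle=\lim\nu\,D_{0,n}\cdots D_{d,n},\qquad (D_1\cdots D_d)=\langle D_1\cdots D_d\mathbf 1\rangle,\qquad h(D)=\lim h_{D_n}(\xi_n)$$
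are finite. In case (II), $\langle D_0\cdots D_d\rangle=0$ when $\mathbf 1$ does not occur.

Two facts are proved in the appendix. By Lemma A.1, the degrees $(D_1\cdots D_d)$ can be computed on any complex model, with $\Delta=1$. By Lemma A.2,
$$h(D)\ge0\quad\text{if, for each }\eta>0,\ D_n+\eta\mathbf 1\text{ is big for almost all }n. \tag{2}$$

To a real subalgebra $\mathfrak s$ we attach $M=(M_{\mathfrak s},0,0)$ and $G=(0,g_{\mathfrak s},0)$. Let $a$ be the largest integer with $(M^aQ^{d-a})>0$, and put $b=d-a$. The class $G$ need not be nef. However, for $\chi\le g_{\mathfrak s}$ the form $H_\chi$ vanishes on $V_{\mathfrak s}\times V_{\mathfrak s}$, so $|H_\chi|\le C(M_{\mathfrak s}H_0)^{1/2}$ on the diagonal. After replacing $Q$ by a multiple,
$$L_\kappa=\kappa M+G+\kappa^{-1}Q\quad\text{is nef for all }\kappa>0. \tag{3}$$

**Lemma 5:** *let $f$ be a function on $U_{\mathbf R}/(U_{\mathfrak s}\cap U_{\mathbf R})$. Wherever $f$ is smooth, we have*
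$$c_1(M)^a\wedge\big(dd^cf(\ell)\big)^b=c_1(M)^a\wedge(\operatorname{Hess}f)^b \tag{4}$$
*on any complex model, and also on $\mathcal Z_n(\mathbf C)$ after rescaling by $\Delta$. Here $\operatorname{Hess}f$ is the $(1,1)$-form obtained by evaluating the Hessian on $\partial\ell,\bar\partial\ell$. If $\mathfrak s$ is transversal to $\mathcal Z$, then $(M^aG^b)>0$.*

*Proof:* by Lemma A.1, the form $c_1(M)$ has generic rank $a$ on each of these varieties. So only the restriction of the second factor to its kernel matters. The difference between $dd^cf(\ell)$ and $\operatorname{Hess}f$ is a multiple of $H_\chi$ with $\chi=df$, which vanishes on this kernel. This gives (4).

For $f=(1+g_{\mathfrak s}^2)^{1/2}$, the integral of (4) on a complex model is $(M^aG^b)$. The integrand is non-negative, and it is positive at the points of transversality where $c_1(M)$ has rank $a$. ∎

**Lemma 6:** *in case* (II)*, if $d>0$, no null subalgebra is transversal to $Z$.*

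*Proof:* otherwise, by Lemma 5, $(L_\kappa^d)$ grows like $\kappa^a$, while $(L_\kappa^{d-1}Q)=O(\kappa^a)$. Choose $\epsilon>0$ with $(L_\kappa^d)>d\epsilon(L_\kappa^{d-1}Q)$ for all large $\kappa$. For $\eta>0$ and $L=L_\kappa+\eta\mathbf 1$, we get
$$\langle L^{d+1}\rangle-(d+1)\epsilon\langle L^dQ\rangle=(d+1)\,\eta\,\big((L_\kappa^d)-d\epsilon(L_\kappa^{d-1}Q)\big)>0 .$$
By (2), $\epsilon h(Q)\le h(L_\kappa)=\kappa^{-1}h(Q)$, so $h(Q)=0$. Then each $\xi_i$ is defined over $K_i$, and $d=0$. ∎

In case (I), the same inequality gives equidistribution. The hypotheses of the next lemma hold for the pair attached to a null subalgebra transversal to $Z'$.

**Lemma 7:** *in case* (I)*, let $M$ be nef and $G$ a class, with $a,b$ defined as above. Assume* (3)*, $h(M)=h(G)=0$ and $(M^aG^b)>0$. Then, for every class $D$,*
$$h(D)=\langle M^aG^bD\rangle/(M^aG^b).$$

*Proof:* let $L$ be nef. Applying (2) to $L-\lambda\mathbf 1$, $\lambda\ge0$, gives $\langle L^{d+1}\rangle\le(d+1)h(L)(L^d)$. Take $L=M+\epsilon E$ with $E$ nef. The right side is $O(\epsilon^{b+1})$, and the left side is at least $\epsilon^b\langle M^{a+1}E^b\rangle$. Therefore every arithmetic intersection number containing $M^{a+1}$ vanishes.

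Let $\mu(D)$ be the right side of the claimed formula. Both $h$ and $\mu$ are linear and take the value 1 at $\mathbf 1$. So it suffices to show that $h(D)\ge\lambda$ whenever $0\le\lambda<\mu(D)$. Write $D=E-E'$ with $E,E'$ nef, and put
$$L=L_\kappa+tE,\qquad L'=tE'+t\lambda\mathbf 1,\qquad t>0.$$
By the vanishing just proved,
$$\lim_{\kappa\to\infty}\frac{\langle L^{d+1}\rangle-(d+1)\langle L^dL'\rangle}{(d+1)\binom da\kappa^a}=\frac{\langle M^aG^{b+1}\rangle}{b+1}+t\,(M^aG^b)\big(\mu(D)-\lambda\big)+O(t^2).$$
The first term is non-negative by (3). So the limit is positive for a small fixed $t$. For large $\kappa$, (2) gives $\kappa^{-1}h(Q)+t(h(D)-\lambda)\ge0$, and we let $\kappa$ tend to infinity. ∎

We now come to the toric step. We use a Euclidean norm because its curvature has mass away from its zero set, and the central periods of $Y$ detect this mass.

**Lemma 8:** *let $\mathfrak s$ be null, and let $\gamma\notin\mathfrak s$ be a central period of $Y$. Then $\mathfrak s'=\mathfrak s+\mathbf C\gamma$ is not transversal to $Z'$.*

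*Proof:* suppose that it is. We work on $Z'_n(\mathbf C)$, and write $g=g_{\mathfrak s}$ and $\ell$ for $\Delta\ell$. Take the $a$-th exterior power of $\Delta dz$ modulo $V_{\mathfrak s}$, and the $b$-th exterior power of $\Delta\theta$ modulo $U_{\mathfrak s}$. Their product is a $(d,0)$-form $\tau$ with values in
$$\textstyle\bigwedge^a(V/V_{\mathfrak s})\otimes\bigwedge^b(U/U_{\mathfrak s}).$$
For $u\in U$, form $\tau\wedge u$ in the second factor. Then $|\tau\wedge u|^2$ is a measure. Let $\mathcal B_R$ be the region where $\|\ell_i\|\le R$ for all $i$. It is a product $\mathcal B_R^+\times Y_R$, with $Y_R\subset Y(\mathbf C)$ compact and independent of $n$.

The Hessian of $g$ is $g^{-1}$ times the Euclidean form on the orthogonal of $\ell$. So, where $g\ne0$, the form (4) for $f=g$ is a positive constant times $g^{-b-2}|\tau\wedge\ell|^2$. Take $\varphi=\psi g^2$, where $\psi\ge0$ is a smooth cut-off function equal to 1 on a large ball. Since $\varphi\le Cg$ and $\mathfrak s$ is null, $h(0,0,\varphi)=0$. The weight of $v_0$ is bounded below, so Lemma 7 gives, for every $R$,
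$$\lim\ \nu\int_{\mathcal B_R}|\tau\wedge\ell|^2=0. \tag{5}$$

Next put $g'=g_{\mathfrak s'}$ and $f'=(1+g'^2)^{1/2}$. Let $\mu'$ be $\nu$ times the measure (4) for $f'$. Its total mass is a positive constant, by Lemma 5 for $\mathfrak s'$, and $\mu'\le C\nu|\tau\wedge\gamma|^2$. We also have $\mu'\le C\nu\,c_1(E)^d$ for a nef class $E=(CH_0,g',f'-g')$. Intersecting $E^d$ with the effective class $(0,\|\cdot\|,0)$ shows that $\int\|\ell\|\,d\mu'=O(1)$. So for $R$ large, half of the mass lies in $\mathcal B_R$, and
$$\lim\ \nu\int_{\mathcal B_R}|\tau\wedge\gamma|^2>0. \tag{6}$$

Fix such an $R$, with $Y_R$ of non-empty interior. The pairs $(\alpha_0,\alpha)$ of forms of degree $\dim Y$ on $P_r$, as in Lemma 1.ii, form a finite-dimensional space. By that lemma and analytic continuation, the seminorm on the left below vanishes wherever the one on the right does. Hence there is a constant $C$ such that, for all pairs,
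$$\int_{Y_R}|\alpha(\gamma)|^2\le C\int_{Y_R}|\alpha_0+\alpha(\ell_r)|^2 .$$

Now fix a smooth point of $\mathcal B_R^+$, and contract with a tangent multivector of top degree at that point. Each coordinate of $\tau\wedge\ell$ becomes a form $\alpha_0+\alpha(\ell_r)$ on $Y$, and the same coordinate of $\tau\wedge\gamma$ becomes $\alpha(\gamma)$. Integrating over $\mathcal B_R^+$, we see that (5) contradicts (6). ∎

The abelian step is the comparison of measures of [U], [Z] and [O1].

**Lemma 9:** *suppose that $P_r$ is an abelian variety, that $\dim Y>0$, and that $\mathfrak s$ is null and transversal to $Z'$. Let $\mathfrak d\subset V_r^m$ be the diagonal. Then $\mathfrak s^m+\mathfrak d$ is not transversal to $Z'^m$.*

*Proof:* the function $\ell$ does not involve the last factor, and $c_1(M)$ has constant coefficients. So the direct image on $Y$ of $\nu\,c_1(M)^a\wedge c_1(G)^b$ is the restriction of a translation-invariant form on $P_r$. These restrictions have bounded mass and lie in a finite-dimensional space. They converge to a non-zero measure $\mu$, with real analytic density on $Y^{sm}$.

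On the $m$-th power of the chain, apply Lemma 7 to the sum of the $m$ copies of $M$ and the sum of the $m$ copies of $G$. As $c_1(M)^{a+1}=0$ on each copy, the resulting measure is a product. So the functional $\varphi\mapsto h(0,0,\varphi)$ on $Y^m$ is a positive multiple of $\mu^{\otimes m}$. Its density is non-zero at a general point of the diagonal.

If the null subalgebra $\mathfrak s^m+\mathfrak d$ were transversal, Lemma 7 would give a second expression for this functional. It would again be a limit of restrictions of invariant forms, and these forms are now killed by contraction with $\mathfrak d$. Since $\mathfrak d$ meets the tangent space of $Y^m$ at every smooth diagonal point, the density would vanish there. This is a contradiction. ∎

*Proof of Theorem 2:* we write $Z$ for the complex model and $\mathfrak g=\mathfrak g(Z)=\bigoplus\mathfrak g(X_i)$. With $\Omega$ as in Lemma 3 and $x\in\Omega$, put
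$$e=\dim(\mathfrak g+\mathfrak s)-\dim(T_xZ+\mathfrak s),\qquad c=\dim\mathfrak p_r/\mathfrak g(Y).$$
We must show that $e=0$. Since $e$ depends only on $\mathfrak s\cap\mathfrak g$, restriction does not change it. We therefore consider only chains in which no $\xi_i$ lies in a proper special subvariety.

It suffices to prove $e\le c$ for all such chains. Indeed, passing to the $m$-th power multiplies $e$ by $m$. On the other hand, $Y^m$ lies in a special subvariety whose algebra is the sum of $\mathfrak g(Y)^m$ and the diagonal of $\mathfrak p_r^m$. So $c$ has not increased after restriction, and we get $me\le c$ for all $m$.

Suppose then that $e>c$, with $\dim P$ minimal. Dividing by a rational ideal of $\mathfrak p_i$ contained in both $\mathfrak g(X_i)$ and all the $T_xZ+\mathfrak s$, $x\in\Omega$, would change neither $e$ nor $c$. Hence

$(*)$ *no non-zero rational ideal of a $\mathfrak p_i$ has these two properties.*

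By Lemma 3, $\mathfrak s$ is transversal to $Z$.

Suppose that $Y$ has a central period $\gamma\ne0$. The line $\mathbf C\gamma$ is a rational ideal, so by $(*)$ it is not contained in $T_xZ+\mathfrak s$ for general $x$. Thus $\gamma\notin\mathfrak s$, and $\mathfrak s+\mathbf C\gamma$ is transversal to $Z$. After adjoining parameters, this contradicts Lemmas 4 and 8.

Therefore $\mathfrak g(Y)=\operatorname{Lie}B$ for an abelian subvariety $B$ of $A_r$. Let $B'$ be a complement of $B$ up to isogeny. The ideal $\operatorname{Lie}B'\oplus U_r$ has dimension $c$. Dividing by it lowers $e$ by at most $c$, and replaces $c$ by 0. By minimality this ideal is zero, so $P_r=B$. Since $e>0$ we have $\dim Z>0$, and Lemma 6 shows that $B\ne0$. Hence $\dim Y>0$.

Let $V_0$ be the intersection of $V_r$ with all the $T_xZ+\mathfrak s$, $x\in\Omega$. Then $\mathfrak s+V_0$ is a subalgebra having the same sum with $T_xZ$ as $\mathfrak s$. By Lemma 3 and $(*)$, it meets $T_xZ$ trivially. Comparing dimensions gives $V_0\subset\mathfrak s$.

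Choose finitely many points $x^1,\dots,x^m$ of $\Omega$ which already cut out $V_0$. Suppose that $t_j\in T_{x^j}Z$ and $v\in V_r$ satisfy $t_j\equiv v$ modulo $\mathfrak s$ for all $j$. Then $v\in V_0\subset\mathfrak s$, so all the $t_j$ vanish. Thus $\mathfrak s^m+\mathfrak d$ is transversal to $Z^m$. Adjoining parameters commutes with taking powers, so Lemmas 4 and 9 give the final contradiction. ∎

## §4. Application to 1-motives and semi-abelian varieties

Theorem 1 holds in every dimension, so the fibre power argument (cf. [S]) makes it uniform. Fix a projective embedding of $P$.

**Corollary:** *for each $\delta$, there exist $\varepsilon>0$ and $\delta'$ with the following property. Let $X/\overline{\mathbf Q}$ have degree at most $\delta$ and satisfy $\mathfrak g(X)=\mathfrak p$. Then the points $x\in X(\overline{\mathbf Q})$ with $h_{\mathfrak s}(x)<\varepsilon$, for some real $\mathfrak s$ of codimension $>\dim X$, lie on a hypersurface of degree at most $\delta'$ which does not contain $X$.*

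*Proof:* take counterexamples $X_n$ for $\varepsilon=1/n$ and $\delta'=n$. They define a variety $X$, of dimension $d$, over a countable subfield of $\overline{\mathbf Q}{}^*$ of finite transcendence degree $e$. Let $m>e$. A diagonal argument gives $m$-tuples of exceptional points which form a generic point of $X^m$ over this field. Its locus over $\overline{\mathbf Q}$ has dimension at most $md+e<m(d+1)$. It contains almost all the $X_n^m$, so it lies in no proper special subvariety of $P^m$. The products of the $m$ subalgebras then contradict Theorem 1. ∎

*Applications:*

1) Fix an abelian variety $A_0$. The 1-motives $[\mathbf Z^s\to\mathcal G]$, with $\mathcal G$ an extension of $A_0$ by $\mathbf G_m^t$, are the points of the torsor over $A_0^s\times(A_0^\vee)^t$ defined by $st$ Poincaré bundles ([D], §10.2). For the smallest special subvariety through such a point, $V_{\mathfrak s}$ and $U_{\mathfrak s}$ correspond to the two graded pieces of the unipotent radical of the Mumford–Tate group (cf. [Be], [J]). The self-dual 1-motives of [B] form special subvarieties along which the second piece consists of symmetric, or antisymmetric, tensors.

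Let $X$ be a non-special family. Outside a proper closed subset, Theorem 1 keeps its members at height at least $\varepsilon$ from *all* degenerations of codimension $>\dim X$. These may come from linear relations, from self-dual subquotients, or from real limits of both. Retaining only $h_{\mathfrak s}(x)\ne0$ for rational $\mathfrak s$ gives the Zilber–Pink statement.

2) Let $\mathcal G$ be a semi-abelian variety over $\overline{\mathbf Q}$. Write $\mathcal G^{[k]}$ for the union of its algebraic subgroups of codimension at least $k$, and $\mathcal G_\varepsilon$ for its points of canonical height at most $\varepsilon$.

*If $X\subset\mathcal G$ lies in no proper algebraic subgroup, then for some $\varepsilon>0$,*
$$X\cap\big(\mathcal G^{[\dim X+1]}+\mathcal G_\varepsilon\big)\quad\text{is not Zariski dense in }X. \tag{7}$$
*If $X$ lies in no proper coset, one may also add any subgroup of finite rank inside the parentheses.*

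Indeed, after an isogeny, the extension parameter $q\in(A_0^\vee)^t$ generates an abelian subvariety $C$. Then $\mathcal G$ is the fibre at $q$ of the Poincaré torsor $P$ over $A_0\times C$. Let $\mathcal G'$ be a connected subgroup, with abelian part $B$. For a character $\chi$ trivial on its torus, $\chi(q)$ is torsion on $B$, so $\chi(C)$ is trivial on $B$. Thus $\mathfrak g(\mathcal G')$ is a rational ideal. Put $\mathfrak s=\mathfrak g(\mathcal G')\oplus\operatorname{Lie}C$, which has the same codimension as $\mathcal G'$. The $\ell_v$ are additive on $\mathcal G$, so $h_{\mathfrak s}=O(\varepsilon)$ on $\mathcal G'+\mathcal G_\varepsilon$, uniformly in $\mathcal G'$.

Because of Ribet points, $X$ may lie in a proper special subvariety of $P$. But the deduction of Theorem 1 from Theorem 2 used only $(\alpha)$, for all $i\le r$, and $(\beta)$. We have just checked $(\alpha)$. In $(\beta)$, the subalgebra $\mathfrak t$ now contains $\operatorname{Lie}C$, and $y$ lies in no proper subgroup of a quotient of $\mathcal G$, so the same argument applies. This proves (7).

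For a subgroup of finite rank, let $p=(p_1,\dots,p_k)$ generate it over $\mathbf Q$, chosen so that the Zariski closure $\mathcal G''$ of $\mathbf Zp$ in $\mathcal G^k$ is connected. A condition $Nx-\sum n_jp_j\in\mathcal G'$, with $N\ne0$, defines a subgroup of $\mathcal G\times\mathcal G''$ of the same codimension as $\mathcal G'$. As in Pink's reduction [Pi], it remains to apply (7) to $X\times\{p\}$.

It would be interesting to let $A$ vary. The resulting statement would contain the relative Bogomolov conjecture for abelian schemes, on which the present method says nothing.

## Appendix

We keep the notation of §3, in either of the cases (I) and (II).

**Lemma A.1:** *for almost all $n$, and for all classes $D_1,\dots,D_d$, the geometric degree of $\nu D_{1,n}\cdots D_{d,n}$ on $\mathcal Z_n$ equals the degree of $D_1\cdots D_d$, with $\Delta=1$, on any complex model.*

*Proof:* a smooth projective fan $\Sigma_i$ in $U_{i,\mathbf R}$ defines a compactification $\overline P_i$ of $P_i$, which is a toric bundle over $A_i$. As in [DCP], we can choose it so that the closure of $\mathcal Z_i$ meets all strata properly. To see this, take a normal crossings compactification of a resolution of $\mathcal Z_i$. The orders of the $u_\chi$ along the boundary map its cone complex to $U_{i,\mathbf R}$. Choose $\Sigma_i$ so that the image of each cone is a union of cones. After the induced subdivision, each cone maps onto a cone of $\Sigma_i$. So a stratum lying over the stratum of $\sigma\in\Sigma_i$ has codimension at least $\dim\sigma$.

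Almost all the $\mathcal Z_{i,n}$, and the complex models, have this property and belong to one irreducible flat family. They therefore have the same homology class in $\overline P_i$. The cohomology of $\overline P_i$ is generated by $H^1(A_i)$ and the boundary divisors. Hence $[m]^*$ is multiplication by $m^k$ in degree $k$, and $[m]_*[\mathcal Z_i]=m^{2d_i}[\mathcal Z_i]$.

By continuity, we may assume that the classes are rational and polyhedral. They then live on the compactification given by a smooth refinement of $\prod\Sigma_i$. For a cycle which meets the strata of $\prod\overline P_i$ properly, the strict transform has the pull-back class, by a count of dimensions. So the degree is multilinear in the classes of the factors.

Finally put $N=\prod N_i$ and $m_i=(N/N_i)^{1/2}$. Rescaling by $\Delta$ is the pull-back by $\prod[m_i]$, divided by $N$. It thus multiplies the degree by $N^{-d}\prod m_i^{2d_i}=\nu^{-1}$. ∎

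The next lemma rests on Faltings' product theorem, in the following form ([E], Theorems 1 and 2 and their Corollary). Given $\epsilon>0$ and the $d_i$, there is a constant $C$ with this property. Let $\Phi\ne0$ be a form on $\prod\mathbf P^{d_i}$ over a number field $F$, of multidegree $(\delta_i)$ with $\delta_{i+1}/\delta_i\ge C$. Suppose that $\Phi$ has index at least $\epsilon$ at a point, for the weights $1/\delta_i$. Then, for some $i$, the $i$-th coordinate of that point lies on a proper subvariety of $\mathbf P^{d_i}$ of degree at most $C$, defined over an extension of $F$ of degree at most $C$, and of height at most
$$C\Big(\operatorname{ht}\Phi+\sum_j\delta_j\Big)\Big/\delta_i .$$
If there is only one factor, one adds a dummy factor.

**Lemma A.2:** *let $D$ be a class such that, for each $\eta>0$, $D_n+\eta\mathbf 1$ is big for almost all $n$. Then $h(D)\ge0$.*

*Proof:* after adding an arbitrarily small polarization, we may assume that the form $M$ of $D$ is rational. Choose $\eta_n>0$ tending to 0 such that $D_n+\eta_n\mathbf 1$ is big. For a large and divisible $k=k_n$, the bundle $k(D_n+\eta_n\mathbf 1)$ has a section $s\ne0$ over $F_n$ of norm at most 1 everywhere. On the smooth locus of $\mathcal Z_n$, it is a regular section of the pull-back of a symmetric line bundle $\mathcal L$ of class $kM\circ\Delta$.

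Embed each $P_i$ by a multiple of $Q_i$. Choose a linear projection $p_i$ to $\mathbf P^{d_i}$, with fixed rational coefficients, which is finite on the closure of $\mathcal Z_i$. It is étale at the generic point $\xi_i$, and so gives local coordinates $t_i$ there. Let $s_\alpha$ be a non-zero Taylor coefficient of $s$ at $\xi$ for which $\sum|\alpha_i|N_i$ is minimal. It is a well-defined vector in the fibre of $\mathcal L$.

*First step: $\sum|\alpha_i|N_i=o(k)$.*

Put $D'=C(Q+\mathbf 1)-D$ in case (I), and $D'=CQ-D$ in case (II). For $C$ large, $D'_n+\eta_n\mathbf 1$ is big. We may assume that its $k$-th multiple has a section $s'\ne0$ of norm at most 1.

Let $\Phi$ be the norm of $ss'$ along $p=\prod p_i$. It is a form over $F_n$ whose degrees $\delta_i$ are comparable to $k/N_i$. By the Nullstellensatz, the metrics of $Q_i$ and of $p_i^*\mathcal O(1)$ agree, up to the fixed multiple, within local constants. Their sum is $O(1+\operatorname{ht}\mathcal Z_{i,n})$. Bounding the coefficients of $\Phi$ by its sup norms, we find that $\operatorname{ht}\Phi+\sum\delta_j$ is $O(k)$ in case (I) and $o(k)$ in case (II).

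Since $s$ divides $p^*\Phi$ near $\xi$, the index of $\Phi$ at $p(\xi)$ is at least that of $s$. If the latter did not tend to 0, the product theorem would place some $p_i(\xi_i)$ on a proper subvariety of bounded degree. In case (I), this subvariety has height $O(N_i)$ and is defined over a field of bounded degree, so it is defined over $K_i'$. In case (II) it has height $o(N_i)$, so it is defined over $K_i$. Both contradict the definition of $\mathcal Z_i$.

*Second step: Cauchy's inequality.*

Fix $\epsilon>0$, and a finite set $S$ of places of $\mathbf Q$ containing infinity and the places of bad reduction of our fixed data. Put $\epsilon_v=\epsilon$ above $S$, and $\epsilon_v=0$ elsewhere.

Consider finitely many rational functions $f$ on $\mathcal Z_i$, defined over its field of definition and not identically zero. Apply the implicit function theorem to local equations of $\mathcal Z_i$, as in Eisenstein's theorem. It bounds the Taylor coefficients of $f/f(\xi_i)$ of order $j$ by $R_{i,v}^{\,j}$, where $R_{i,v}\ge1$ and $\sum_v n_v\log R_{i,v}=O(N_i)$. Indeed, only the coefficients of the equations and of the $f$, the coordinates of $\xi_i$, the $f(\xi_i)^{-1}$ and an inverse Jacobian occur, and all have height $O(N_i)$. Hence there are radii $\rho_{i,v}\le1$ with
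$$\sum_v n_v\log\rho_{i,v}^{-1}=O(N_i),$$
such that $p_i$ has an analytic inverse on the polydisc $|t_i|_v<\rho_{i,v}$, on which $|f/f(\xi_i)-1|_v<1$. Above $S$, we can make this last quantity as small as we please.

Take for the $f$ a Jacobian minor, the ratios of projective coordinates of $A_i$ for finitely many embeddings, and the $u_\chi$ divided by rational sections of the $\mathcal L_\chi$, for a basis of $\Gamma_i$. Canonical metrics are model metrics outside $S$, and uniformly continuous perturbations of such metrics above $S$. So, on the product of the polydiscs, $\Delta\ell_v$ varies by $O(\epsilon_v)$. The form $M\circ\Delta$ has bounded coordinates in a fixed basis of $NS(A)$. Hence $\mathcal L$ has a frame there whose logarithmic norm varies by $O(k\epsilon_v)$.

The functions $g$ and $\varphi$ are Lipschitz. Cauchy's inequality, for the metric of $k(D_n+\eta_n\mathbf 1)$, therefore gives
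$$\log\|s_\alpha\|_v\le\sum_i|\alpha_i|\log\rho_{i,v}^{-1}+O(k\epsilon_v),$$
where the last constant does not depend on $\epsilon$. Summing over $v$ and using the first step, we obtain
$$-k\big(h_{D_n}(\xi_n)+\eta_n\big)\le o(k)+O(k\epsilon).$$
As $\epsilon$ is arbitrary, $h(D)\ge0$. ∎
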